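\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZN}{\Z_N}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bs}{\mathbf s}
\newcommand{\bfe}{\mathbf e}
\newcommand{\vs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\LIG}{\operatorname{LIG}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
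\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The periodic directed landscape from the Pitman transform]{The periodic directed landscape from the periodic Pitman transform: construction and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the periodic directed landscape as an explicit function of one sequence of independent Brownian motions on the circle. Periodic Pitman transforms turn this sequence into Brownian motions with any prescribed drift. We prove that, as the drift tends to $-\infty$, the centered last-passage values across the new sequence converge in probability. This answers a question of Aggarwal, Corwin, and Schmid. We also prove that the inverse-gamma polymer in a periodic environment converges to the same limit, for every shape parameter and in every direction. Both results come from one estimate, which says that a long block of columns can be exchanged for a much shorter block with a different parameter at the cost of a polynomially small error. The only integrable inputs to this estimate are the braid relations, the invariance of partition functions, and the Burke property. In particular, the construction and the convergence proof use no determinantal formula, no line ensemble, and no property of the full-space directed landscape.
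\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The directed landscape of Dauvergne, Ortmann, and Vir\'ag \cite{DOV} is the expected scaling limit of planar last-passage and polymer models in the KPZ universality class. Its construction starts from the fact that Pitman transforms preserve last-passage values, which reduces the problem to the study of the Airy line ensemble. More recently, Dauvergne and Vir\'ag \cite{DV26} built the landscape from a sequence of independent Brownian motions. The periodic theory has developed along other lines. Limiting distributions for periodic TASEP were computed by Bethe ansatz \cite{Pro16,BL19,BLL26}. Aggarwal, Corwin, and Schmid \cite{ACS} then constructed the periodic directed landscape by gluing together patches of full-space landscapes, and they obtained it as a limit of periodic exponential last-passage percolation and periodic ASEP.

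A periodic Pitman transform was introduced by Corwin, Gu, and Sorensen \cite{CGS}. Engel, Kra-Caskey, Lazorenko, Maia de Oliveira, Sorensen, Wong, Xu, and Zhang \cite{EKL} proved that it satisfies braid relations, preserves polymer partition functions, and has an inhomogeneous Burke property. They asked in \cite[Section 1.4]{EKL} whether this invariance can lead to a construction of the periodic directed landscape and to a proof of convergence. They also pointed out an obstacle: the periodic transform does not order its outputs, so it does not produce a line ensemble. On the other side, gluing gives an inexplicit object, and \cite[Section 1.3]{ACS} asks whether the periodic landscape has a description like those of \cite{DOV,DV26}.

This paper answers both questions. Our first main result, Theorem \ref{thm:construction}, constructs the periodic directed landscape from independent Brownian motions by means of periodic Pitman transforms. Our second, Theorem \ref{thm:polymer}, shows that the periodic inverse-gamma polymer of \cite{CGS,EKL} converges to it. To our knowledge, no positive-temperature polymer was previously known to converge to this limit.

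\subsection{The Pitman transform of periodic lines}

A \emph{line} is a continuous function $f:\R\to\R$ such that $f(0)=0$ and $f(x+1)-f(x)$ is constant. We call this constant the \emph{slope} $\vs(f)$. Lines carry the topology of uniform convergence on $[0,1]$. A \emph{Brownian line with drift $\vartheta$} is a line whose restriction to $[0,1]$ is a Brownian motion with variance $2$ and drift $\vartheta$. Conditioning it to have slope $s$ gives a \emph{bridge with slope $s$}. The \emph{periodic Pitman transform} of two lines is
\be\label{eq:pitman}
\Pcal(f,g)=\bigl(T(f,g),D(f,g)\bigr):=(f-M,\ g+M),\qquad M(x):=\max_{[x-1,x]}(f-g)-\max_{[-1,0]}(f-g).
\ee
It exchanges the two slopes. Given a list $(f_1,\ldots,f_n,g_1,\ldots,g_m)$, we \emph{pull $g_1,\ldots,g_m$ through $f_1,\ldots,f_n$} by applying $\Pcal$ to neighboring pairs so as to carry $g_1$ to the first position, then $g_2$ to the second, and so on. For example, the first output is
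\[
T\bigl(f_1,T(f_2,\ldots,T(f_n,g_1)\ldots)\bigr).
\]
When the $f_i$ are random and $n$ is large, the outputs remember only the slopes of the $g_i$.

\begin{proposition}\label{prop:shear}
Let $W=(W_1,W_2,\ldots)$ be independent Brownian lines with drift $0$. Let $\bs=(s_1,s_2,\ldots)$ be a random real sequence that is conditionally independent of $W$ given the slopes of $W$. Almost surely, there is a sequence of lines $\Scal^{\bs}W$ with the following property. For each $m$ and all sufficiently large $n$, if any lines with slopes $s_1,\ldots,s_m$ are pulled through $W_1,\ldots,W_n$, then the first $m$ outputs are the first $m$ terms of $\Scal^{\bs}W$. Given $\bs$ and the slopes of $W$, the terms of $\Scal^{\bs}W$ are independent bridges with slopes $s_1,s_2,\ldots$.
\end{proposition}

For $a\ge1$, we set
\be\label{eq:Wa}
W^a:=\Scal^{\bs}W,\qquad\text{where}\quad s_i=\vs(W_i)-2a .
\ee
Thus $W^a$ is a function of $W$, and its terms are independent Brownian lines with drift $-2a$.

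\subsection{Construction of the periodic directed landscape}

For a sequence $f=(f_1,f_2,\ldots)$ and integers $0\le m\le n$, define the last-passage value
\[
f[x,m\to y,n]:=\sup_{x=x_m\le\cdots\le x_n=y}\ \sum_{i=m+1}^n\bigl(f_i(x_i)-f_i(x_{i-1})\bigr),
\]
with $\sup\varnothing=-\infty$. For $0\le s\le t$, put
\be\label{eq:La}
\Lcal^a(x,s;y,t):=W^a\Bigl[x+\frac m{2a^2},\,m\to y+\frac n{2a^2},\,n\Bigr]-\frac{n-m}a,\qquad m=\lfloor a^3s\rfloor,\quad n=\lfloor a^3t\rfloor .
\ee
Let $\R^4_\uparrow=\{(x,s;y,t):0\le s<t\}$. We write $\Lcal_{s,t}(x,y)=\Lcal(x,s;y,t)$, and for a function $h$ and a kernel $\Kcal$ we write $(h\star\Kcal)(y)=\sup_{x\in\R}\bigl(h(x)+\Kcal(x,y)\bigr)$.

\begin{theorem}\label{thm:construction}
As $a\to\infty$, $\Lcal^a$ converges in probability, uniformly on compact subsets of $\R^4_\uparrow$, to a random continuous function $\Lcal$. The limit satisfies $\Lcal(x+1,s;y+1,t)=\Lcal(x,s;y,t)$, and its law is invariant under shifts of space and forward shifts of time. Moreover, the following hold.
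\begin{enumerate}[label=(\roman*),font=\normalfont]
\item\label{it:indep} The kernels $\Lcal_{s_i,t_i}$ are independent whenever the intervals $(s_i,t_i)$ are disjoint.
\item\label{it:comp} Almost surely, $\Lcal_{s,t}(x,y)=\max_z\bigl(\Lcal_{s,r}(x,z)+\Lcal_{r,t}(z,y)\bigr)$ for all $s<r<t$ and all $x,y$.
\item\label{it:local} For each closed interval $I$ of length less than $1$ there are $C,c>0$ with the following property. For every $\delta\in(0,1]$, $\Lcal$ can be coupled with the full-space directed landscape so that, with probability at least $1-Ce^{-c\delta^{-3/2}}$, the two agree for all $x,y\in I$ and $0\le s<t\le\delta$.
\item\label{it:rate} Let $h$ be an independent Brownian line with drift $0$, and let $t>0$. Then $h\star\Lcal_{0,t}-(h\star\Lcal_{0,t})(0)$ is a Brownian line with drift $0$. For every $\nu>0$ there is $C=C(\nu,t)$ such that, for all $y\in\R$ and $a\ge1$,
\[
\Prob\Bigl(\bigl|(h\star\Lcal^a_{0,t})(y)-(h\star\Lcal_{0,t})(y)\bigr|>a^{-1/9}\Bigr)\le Ca^{-\nu}.
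\]
\end{enumerate}
\end{theorem}

Independent increments, metric composition, and local agreement with the full-space landscape are the three properties that characterize the periodic directed landscape in \cite[Theorem B]{ACS}. The object in \cite{ACS} lives on the cylinder, and in our notation it is $\max_{m\in\Z}\Lcal(x,s;y+m,t)$ (see Remark \ref{rem:cylinder}). Our $\Lcal$ is its lift to the plane, which also records winding numbers. None of our proofs relies on \cite{ACS}, and the full-space landscape enters only in Item \ref{it:local}.

\subsection{Convergence of the periodic inverse-gamma polymer}

We write $X\sim\LIG(\alpha)$ if $e^{-X}$ has the gamma distribution with shape $\alpha$ and scale $1$. The density of $X$ is $\Gamma(\alpha)^{-1}\exp(-\alpha x-e^{-x})$, its mean is $-\psi(\alpha)$, and its variance is $\psi'(\alpha)$, where $\psi$ is the digamma function.

Fix $\gamma>0$. Let $X_{k,i}\sim\LIG(\gamma)$ be independent for $k\ge1$ and $i\in\ZN$, and extend them periodically in $i$. For $m<n$, let
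\[
Z_{m,n}(i,j):=\sum_{\pi}\prod_{(k,l)\in\pi}e^{X_{k,l}},
\]
where the sum is over up-right paths in $\Z^2$ from $(m+1,i)$ to $(n,j)$. Let $Z_{m,m}$ be the identity matrix. For $\rho,b>0$, define
\be\label{eq:constants}
v_b:=\frac{\psi'(b)}{\psi'(\rho)},\qquad \kappa_b:=-\frac{\psi''(b)+v_b\psi''(\rho)}2,\qquad \eta:=\sqrt{\frac{N\psi'(\rho)}2},\qquad \tau_b:=\frac{\kappa_b}{\eta^3}.
\ee
Choose $\rho\in(0,\gamma)$ and put $b=\gamma-\rho$. As $\rho$ varies, the direction $v_b$ takes every value in $(0,\infty)$. Define
\be\label{eq:LN}
\Lcal_N(x,s;y,t):=\frac1\eta\Bigl(\log Z_{m,n}(i,j)+(j-i)\psi(\rho)+(n-m)\psi(b)\Bigr),
\ee
where $m=\lfloor s/\tau_b\rfloor$, $n=\lfloor t/\tau_b\rfloor$, $i=\lfloor Nx+mv_b\rfloor$, and $j=\lfloor Ny+nv_b\rfloor$. One unit of time corresponds to order $N^{3/2}$ columns.

\begin{theorem}\label{thm:polymer}
For all $0<\rho<\gamma$, $\Lcal_N$ converges in distribution to $\Lcal$ as $N\to\infty$, uniformly on compact subsets of $\R^4_\uparrow$.
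\end{theorem}

The full-space version of Theorem \ref{thm:polymer} is due to Zhang \cite{Zha25}. It is suggested in \cite[Section 1.3]{ACS} that gluing, with additional estimates, should carry that result over to periodic geometries. Our proof does not use the full-space result.

\subsection{The method and its relation to earlier work}

We make use of the feature that appeared to be an obstacle. The outputs of the periodic transform are independent, so families of columns with different parameters can be woven into an array indexed by $\Z^d$, in which every monotone path carries independent columns. A height function that is evolved along such a path depends only on the end point of the path. We show that, up to a small error, it depends only on one linear function of the end point, which is the time variable of the landscape (Theorem \ref{thm:exchange}). In this way the $N^{3/2}$ columns of the polymer are exchanged for a bounded number of columns, and these converge to Brownian lines by Donsker's theorem.

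The reason is as follows. After centering, the mean height increment produced by one column is a function of the local slope that vanishes to second order. Time is normalized so that the quadratic terms of any two directions of the array agree. What remains is cubic, and it is small after averaging. We average each spatial scale along its own auxiliary direction of the array, whose columns erase the information at exactly that scale. No spectral gap estimate is needed, and no fluctuation exponent has to be known in advance.

Several of the ideas have precedents. Theorem \ref{thm:construction} is modeled on the full-space result of \cite{DV26}, where Pitman transforms also give a coupling in which Brownian last-passage percolation converges in probability. The map of \cite{DV26} is a bijection, and we do not prove an inverse statement here. Exchanging lines with different parameters goes back to Baxter \cite{Bax78}, and it was used to prove universality statements in \cite{GM14,DKKMO}. The decomposition over scales follows the proof of the second-order Boltzmann--Gibbs principle by Gon\c calves and Jara \cite{GJ14}. Proposition \ref{prop:erase} is a bound of Kipnis--Varadhan type \cite{KV86}, proved with forward and backward martingales as in \cite{LZ88}. Proposition \ref{prop:shear} is a one force--one solution principle in the spirit of \cite{Sin91}, and the comparison with stationary solutions in Section \ref{sec:tight} is the method of Cator and Pimentel \cite{CP15}.

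\subsection{Organization of the paper}
In Section \ref{sec:arrays} we build the arrays and prove Proposition \ref{prop:shear}. Section \ref{sec:averaging} contains the averaging lemmas, which we combine in Section \ref{sec:exchange} to prove the exchange estimate. We deduce tightness in Section \ref{sec:tight} and prove Theorems \ref{thm:construction} and \ref{thm:polymer} in Section \ref{sec:proofs}. The results that we quote are stated in Appendix \ref{sec:inputs}.

\subsection{Notation and conventions}
The parameter $\rho$ ranges over a fixed compact subset of $(0,\infty)$, and $b$ ranges over a fixed interval $(0,\bar b]$. Constants $C,c>0$ may depend on these sets and on the order $p\ge2$ of the norm $\|\cdot\|_p$ of $L^p(\Prob)$. They do not depend on $N$, $\rho$, or $b$. We write $A\asymp B$ if $cB\le A\le CB$. The function $b\mapsto\kappa_b$ is continuous and decreasing, and $\kappa_b\sim b^{-3}$ as $b\to0$. We call
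\be\label{eq:scale}
a:=\tau_b^{-1/3}\asymp b\sqrt N
\ee
the \emph{scale} of $b$, and we only consider $b$ whose scale is at least $1$. A \emph{test function} is a function $\varphi$ that is supported on an interval of length $1$ and satisfies $\int\varphi^2\le1$. We often use Burkholder's inequality in the form
\be\label{eq:burk}
\Bigl\|\sum_k\xi_k\Bigr\|_p\le C\Bigl(\sum_k\|\xi_k\|_p^2\Bigr)^{1/2}\qquad\text{for martingale differences }\xi_k .
\ee

\section{Pitman arrays}\label{sec:arrays}

\subsection{Arrays of columns}
A \emph{column} is a vector $\bX\in\R^{\ZN}$, and $\vs(\bX)$ is the sum of its entries. The discrete transform $\Pcal=(T,D)$ and the matrices $H(\bX)$ are recalled in Appendix \ref{sec:inputs}. A \emph{height function} is a map $h:\Z\to\R$ whose increments $\nabla h(i)=h(i)-h(i-1)$ are $N$-periodic. A column acts on height functions by
\be\label{eq:action}
(h\circledast\bX)(i):=\log\sum_{k=i-N+1}^{i}e^{h(k)+X_k+\cdots+X_i}.
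\ee

\begin{lemma}\label{lem:action}
Let $h$ be a height function, and let $\bX,\bX'$ be columns.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item\label{it:D} $\nabla(h\circledast\bX)=D(\nabla h,\bX)$.
\item\label{it:geom} If $\vs(\bX)<\vs(\nabla h)$, then $e^{h\circledast\bX}=\bigl(1-e^{\vs(\bX)-\vs(\nabla h)}\bigr)\,e^hH(\bX)$ as row vectors.
\item\label{it:inv} $h\circledast\bX\circledast\bX'=h\circledast T(\bX,\bX')\circledast D(\bX,\bX')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:discrete}, $D(\nabla h,\bX)=\nabla u$ with $u(i)=\log\sum_{j=i}^{i+N-1}e^{h(j+1)-X_{i+1}-\cdots-X_j}$. The substitution $k=j+1-N$ gives $u=h\circledast\bX+\vs(\nabla h)-\vs(\bX)$, which proves \ref{it:D}. Replacing $k$ by $k-N$ multiplies the summand in \eqref{eq:action} by $e^{\vs(\bX)-\vs(\nabla h)}$, which proves \ref{it:geom}. When $\vs(\nabla h)$ exceeds both $\vs(\bX)$ and $\vs(\bX')$, Item \ref{it:inv} follows from \ref{it:geom} and Theorem \ref{thm:EKL}\ref{it:H}. Both sides are real analytic in $\nabla h$, so it holds in general.
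\end{proof}

A random column has \emph{type $b$} if its entries are independent $\LIG(\rho+b)$ variables. A lattice path in $\Z^d$ is \emph{monotone} if its steps are standard basis vectors $\bfe_j$.

\begin{lemma}\label{lem:array}
Given $b_1,\ldots,b_d$ and a finite box in $\Z_{\ge0}^d$ with a corner at $0$, one can assign a random column to every edge of the box so that the following hold.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item The two monotone paths around any unit square carry pairs of columns that are related by $\Pcal$.
\item The columns along any monotone path are independent, and an edge in direction $\bfe_j$ carries a column of type $b_j$.
\end{enumerate}
These properties determine the joint law of the columns.
\end{lemma}

\begin{proof}
Monotone paths from $0$ to the opposite corner are words in the letters $1,\ldots,d$. Place independent columns $\bX=(\bX_1,\bX_2,\ldots)$ of the required types along the sorted word. For any other word $\pi$, let $\sigma_\pi$ be the permutation that carries the sorted word to $\pi$ and keeps equal letters in order, and place $\Pcal_{\sigma_\pi}\bX$ along $\pi$. If $\pi$ and $\pi'$ have the same $k$th edge, then $\sigma_{\pi'}\sigma_\pi^{-1}$ permutes the positions before $k$ and the positions after $k$ separately. By Theorem \ref{thm:EKL}\ref{it:braid}, the two paths assign the same column to that edge. The first property is now clear, and the second follows from Theorem \ref{thm:EKL}\ref{it:burke}. Finally, the first property determines all the columns from those on one path.
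\end{proof}

We call this assignment an \emph{array}, and we always take the box large enough for the purpose at hand. Let $h_0$ be a height function, independent of the array, such that $h_0(0)=0$ and $\nabla h_0$ has type $0$. Let $h_\bn$ be the result of applying to $h_0$ the columns along a monotone path from $0$ to $\bn$. By Lemma \ref{lem:action}\ref{it:inv}, it does not depend on the path. By Lemma \ref{lem:action}\ref{it:D} and Theorem \ref{thm:EKL}\ref{it:burke}, we have the following \emph{stationarity}: $\nabla h_\bn$ has type $0$ and is independent of the part of the array in $\bn+\Z^d_{\ge0}$. Extend $h_\bn$ to $\R$ by linear interpolation, and define the rescaled height
\be\label{eq:fh}
\fh(\bn,x):=\frac1\eta\Bigl(h_\bn(y)+y\psi(\rho)+\sum_jn_j\psi(b_j)\Bigr),\qquad\text{where}\quad y=Nx+\sum_jn_jv_{b_j}.
\ee
By stationarity and \eqref{eq:burk},
\be\label{eq:space}
\|\fh(\bn,x)-\fh(\bn,x')\|_p\le C|x-x'|^{1/2}\qquad\text{for }|x-x'|\le1 .
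\ee

\subsection{Arrays of lines}\label{sec:lines}
To a column $\bX$ associate the line $\widehat\bX$ that is linear on each interval $[\frac{i-1}N,\frac iN]$, with increment $(X_i+\psi(\rho))/\eta$ there. Since $\eta^{-1}\log N\to0$, the action \eqref{eq:action} converges under this rescaling to
\[
(h\circledast g)(y):=\max_{x\in[y-1,y]}\bigl(h(x)+g(y)-g(x)\bigr).
\]
By Lemma \ref{lem:action}\ref{it:D} and \eqref{eq:discrete}, if $\widehat\bX\to f$ and $\widehat\bX'\to g$ as $N\to\infty$, then the lines associated with $\Pcal(\bX,\bX')$ converge to $\Pcal(f,g)$. Every line is such a limit, so the transform \eqref{eq:pitman} also generates an action of the symmetric group.

If $\bX$ has type $b$ and $\eta b\to a\in\R$, then Donsker's theorem shows that $\widehat\bX$ converges in distribution to a Brownian line with drift $-2a$. Hence $\Pcal$ maps two independent Brownian lines to two independent Brownian lines with the drifts exchanged. Conditioning on the slopes, which $\Pcal$ exchanges, gives the same statement for bridges with almost every pair of slopes. It holds for every pair because $\Pcal$ is continuous. We refer to these facts as the Burke property for lines.

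Lemma \ref{lem:array} therefore has a version for lines. In a \emph{Brownian array with scales $a_1,\ldots,a_d\ge1$}, the edges in direction $\bfe_j$ carry Brownian lines with drift $-2a_j$, and $h_0$ is an independent Brownian line with drift $0$. The rescaled height is
\[
\fh(\bn,x):=h_\bn\Bigl(x+\sum_j\frac{n_j}{2a_j^2}\Bigr)-\sum_j\frac{n_j}{a_j}.
\]
If $b$ has a fixed scale $a$ and $N\to\infty$, then $\eta b\to a$, $v_b/N\to1/(2a^2)$, and $\psi(b)/\eta\to-1/a$. So a Brownian array and its rescaled height are the joint limit in distribution of arrays of columns with the same scales and their rescaled heights.

\subsection{Proof of Proposition \ref{prop:shear}}
We condition on $\bs$ and on the slopes of $W$. The function $M$ in \eqref{eq:pitman} is monotone. Indeed, the maximum over $[x-1,x]$ equals the supremum over $(-\infty,x]$ if $\vs(f)\ge\vs(g)$, and it equals the supremum over $[x-1,\infty)$ otherwise. Hence
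\be\label{eq:Tclose}
\sup_{[0,1]}|T(f,g)-f|\le|\vs(f)-\vs(g)| .
\ee

Let $\chi$ be a continuous $1$-periodic function with values in $[0,1]$ that equals $1$ on $\Z$ and vanishes outside $\Z+(-\frac18,\frac18)$. Let $\Lambda$ be large in terms of $s_1$. Call three lines $(f_1,f_2,f_3)$ a \emph{gate} if their slopes lie in $[-1,1]$ and, on $[0,1]$, they are within distance $2$ of $\Lambda\chi(\cdot-\frac34)$, $\Lambda\chi(\cdot-\frac14)$, and $0$, respectively. We claim that the result of pulling a line $g$ of slope $s_1$ through a gate does not depend on $g$.

Put $g_2=T(f_3,g)$ and $g_1=T(f_2,g_2)$. By \eqref{eq:Tclose}, $g_2$ and $g_1-f_2$ are bounded on $[-2,2]$ by a constant that depends only on $s_1$. For $x\in[\frac38,\frac98]$, the maximum of $f_2-g_2$ over $[x-1,x]$ therefore equals its maximum over $[\frac18,\frac38]$. Thus $g_1-f_2$ is constant on $[\frac38,\frac98]$. Since $\vs(g_1)=s_1$, the restriction of $g_1$ to $[\frac38,\frac98]+\Z$ depends on $g$ only through an additive constant. For every $x$, the maximum of $f_1-g_1$ over $[x-1,x]$ is attained in $[\frac58,\frac78]+\Z$. So $T(f_1,g_1)$ does not depend on $g$, as claimed.

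Almost surely, $W$ contains infinitely many consecutive triples that are gates. Pull one line of slope $s_1$ through $W_1,\ldots,W_n$. For each $k$, the first output and the next $k$ outputs do not depend on $n$ or on the chosen line, once $W_{k+1},\ldots,W_n$ contains a gate. Choosing the line to be an independent bridge and using the Burke property, we see that the limiting outputs are independent bridges with slopes $s_1,\vs(W_1),\vs(W_2),\ldots$. In particular, the sequence left behind has the same conditional law as $W$. We apply the same argument to it with $s_2$ in place of $s_1$, and the proposition follows by induction on $m$. \qed

\begin{lemma}\label{lem:sides}
Suppose that the pair $(\bs,\bs')$ is conditionally independent of $W$ given the slopes of $W$. Suppose also that all the $s_i$ and $s_i'$ are independent Gaussian variables with variance $2$ and means $-2a$ and $-2a'$, respectively. Then the first $m$ terms of $\Scal^{\bs}W$ and the first $m'$ terms of $\Scal^{\bs'}W$ are the lines on the two coordinate axes of an $m\times m'$ Brownian array with scales $a,a'$.
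\end{lemma}

\begin{proof}
Pull lines with slopes $s_1,\ldots,s_m,s'_1,\ldots,s'_{m'}$ through $W_1,\ldots,W_n$, with $n$ large. By Proposition \ref{prop:shear}, the first $m+m'$ outputs are independent Brownian lines, and the first $m$ of them are the terms of $\Scal^{\bs}W$. Place them along the bottom and right sides of the array. The left side is obtained by pulling the last $m'$ of them through the first $m$. Since the transforms generate a group action, we may instead exchange the two blocks before pulling them through $W$. This gives the first $m'$ terms of $\Scal^{\bs'}W$.
\end{proof}

\section{Averaging lemmas}\label{sec:averaging}

\subsection{The increment produced by one column}
Let $\bX$ have type $b$, and let $\bY=\nabla h$ be an independent column with independent $\LIG(\rho-\theta)$ entries. We write $\E_\theta$ for the expectation, and we omit the subscript when $\theta=0$. For $1\le R\le N$, put
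\[
q_R(i):=\log\sum_{k=i-R+1}^ie^{h(k)-h(i)+X_k+\cdots+X_i},
\]
so that $q_N=h\circledast\bX-h$. Extend $q_R$ and $h$ to $\R$ by linear interpolation, and set
\[
d_R(y):=q_R(y+v_b)+h(y+v_b)-h(y)+v_b\psi(\rho)+\psi(b).
\]
With $y$ as in \eqref{eq:fh}, we have
\be\label{eq:step}
\fh(\bn+\bfe_j,x)-\fh(\bn,x)=\eta^{-1}d_N(y),
\ee
where $d_N$ is computed from $h_\bn$ and the column on the edge from $\bn$ to $\bn+\bfe_j$.

\begin{lemma}\label{lem:one}
For $|\theta|\le\min(b,\rho)/2$,
\be\label{eq:mean}
\bigl|\E_\theta\, d_R(y)-\kappa_b\theta^2\bigr|\le Cb^{-1}\bigl(|\theta/b|^3+e^{-cRb^2}\bigr).
\ee
For $\theta=0$, we have $\|d_R(y)\|_p\le Cb^{-1}$ and $\|d_N(y)-d_R(y)\|_p\le Cb^{-1}e^{-cRb^2}$.
\end{lemma}

\begin{proof}
For fixed $i$, the variables $q_R(i)$ with $R\le N$ use each site of $\ZN$ at most once. We may therefore compute their law with independent variables indexed by $\Z$, and then $q_\infty(i)$ is defined as well. It is the stationary solution of the recursion $e^{q(i)}=e^{X_i}(1+e^{q(i-1)-Y_i})$. This solution is unique, because $X_i-Y_i$ has negative mean. The law $\LIG(b+\theta)$ is invariant for the recursion, since the product of independent $\mathrm{Gamma}(\rho+b)$ and $\mathrm{Beta}(b+\theta,\rho-\theta)$ variables is $\mathrm{Gamma}(b+\theta)$. Thus $q_\infty(i)\sim\LIG(b+\theta)$, as in \cite{Sep12}. Since $X_i\le q_R(i)\le q_\infty(i)$, we get $\|q_R(i)\|_p\le C/b$.

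We have $q_R(i)=X_i+\log\sum_{m<R}e^{S_m}$, where $S$ is a random walk with $S_0=0$. Its steps have mean at most $-2c_1b$ for some $c_1>0$, and they have uniformly bounded exponential moments near the origin. So $\exp(cb(S_m+c_1bm))$ is a supermartingale for small $c$, and $\Sigma=\sup_m(S_m+c_1bm)$ satisfies $\Prob(\Sigma>u)\le e^{-cbu}$. If $Rb^2$ exceeds a large constant, then
\[
\sum_{m\ge R}e^{S_m}\le Cb^{-1}e^{\Sigma-c_1bR}\le e^{\Sigma-c_1bR/2}.
\]
Hence $q_\infty(i)-q_R(i)$ is at most $e^{-c_1bR/4}$ when $\Sigma\le c_1bR/4$, and it is always at most $\Sigma+1$. This gives $\|q_\infty(i)-q_R(i)\|_p\le Cb^{-1}e^{-cRb^2}$. For bounded $Rb^2$ the same bound follows from the first paragraph.

The last two claims of the lemma now follow from \eqref{eq:burk} and $v_b\le Cb^{-2}$. Up to the error just estimated, $\E_\theta d_R(y)$ equals
\be\label{eq:taylor}
\psi(b)-\psi(b+\theta)+v_b\bigl(\psi(\rho)-\psi(\rho-\theta)\bigr)=\kappa_b\theta^2+O(b^{-4}|\theta|^3),
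\ee
which proves \eqref{eq:mean}.
\end{proof}

\subsection{Spatial averages}

\begin{lemma}\label{lem:range}
Attach independent random variables to the sites of $\ZN$, and fix $z\in\R$ and $R\ge1$. For each $x$, let $g_x$ be a centered function of the variables within distance $R$ of $Nx+z$. Then, for every test function $\varphi$,
\[
\Bigl\|\int\varphi(x)g_x\,dx\Bigr\|_p\le C\sqrt{R/N}\,\sup_x\|g_x\|_p .
\]
\end{lemma}

\begin{proof}
We may assume $R\le N$. Cut the support of $\varphi$ into intervals $I_k$ of length comparable to $R/N$. They fall into a bounded number of classes, in each of which the integrals $\int_{I_k}\varphi g$ are independent. Apply \eqref{eq:burk} together with $(\int_{I_k}|\varphi|)^2\le|I_k|\int_{I_k}\varphi^2$.
\end{proof}

The next lemma is a form of the equivalence of ensembles.

\begin{lemma}\label{lem:ensembles}
Let $Y_1,Y_2,\ldots$ be independent $\LIG(\rho)$ variables, and let $S_j$ be the sum of the first $4^j\ell_0$ of them. Let $f$ be a function of $Y_1,\ldots,Y_{\ell_0}$ with $\E[fS_0^k]=0$ for $k=0,1,2$. Then $\|\E[f\mid S_j]\|_p\le C8^{-j}\|f\|_p$ for all $j\ge1$.
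\end{lemma}

\begin{proof}
Let $p'$ be the conjugate exponent of $p$, let $G$ be smooth with compact support, and put $\Phi(u)=\E\, G(u+S_j-S_0)$. Then $\E[fG(S_j)]=\E[f\Phi(S_0)]$. The law of $S_0$ is log-concave with variance at most $C\ell_0$. Three applications of Theorem \ref{thm:poincare} give a polynomial $P$ of degree at most $2$ with
\[
\|(\Phi-P)(S_0)\|_{p'}\le C\ell_0^{3/2}\|\Phi'''(S_0)\|_{p'} .
\]
Choose three disjoint groups of $4^{j-1}\ell_0$ terms of $S_j-S_0$, and let $\xi_1,\xi_2,\xi_3$ be the averages of the centered variables $\rho-e^{-Y_i}$ over these groups. Integration by parts gives $\Phi'''(u)=\E[G(u+S_j-S_0)\,\xi_1\xi_2\xi_3]$. By H\"older's inequality and \eqref{eq:burk}, $\|\Phi'''(S_0)\|_{p'}\le C(4^j\ell_0)^{-3/2}\|G(S_j)\|_{p'}$. Since $\E[fP(S_0)]=0$, we obtain $|\E[fG(S_j)]|\le C8^{-j}\|f\|_p\|G(S_j)\|_{p'}$, and the lemma follows by duality.
\end{proof}

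\subsection{Averages along one direction of an array}
Let $\bY_0$ have type $0$, let $\bX_0,\bX_1,\ldots$ be further independent columns of type $b$, and put $\bY_{l+1}=D(\bY_l,\bX_l)$. We show that functions of the fine structure of $\bY_l$, on lengths much smaller than $b^{-2}$, average out as if they were independent in $l$.

\begin{proposition}\label{prop:erase}
Let $K,\ell\ge1$ satisfy $K\ell\le b^{-2}\le N/K$, and let $z_0,z_1,\ldots\in\R$. For each $l$ and $x$, let $B_{l,x}\subset\ZN$ be an arc of at most $\ell$ sites within distance $\ell$ of $Nx+z_l$. Let $f_{l,x}$ be a function of the entries of $\bY_l$ in $B_{l,x}$, with $\|f_{l,x}\|_{2p}\le1$, whose conditional expectation given the sum of these entries is zero. Then, for every $\nu>0$, every $L\ge1$, and every test function $\varphi$,
\[
\Bigl\|\frac1L\sum_{l=0}^{L-1}\int\varphi(x)f_{l,x}\,dx\Bigr\|_p\le C_\nu\Bigl(\frac1{b\sqrt{NL}}+K^{-\nu}\Bigr).
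\]
\end{proposition}

\begin{proof}
Fix $\nu'$ large in terms of $\nu$ and $p$, and let constants depend on $\nu'$. The left side is at most $1$, so we may assume that $K$ is large. In the first two steps we fix $l$ and $x$, write $f,\bX,\bY,\bY'$ for $f_{l,x},\bX_l,\bY_l,\bY_{l+1}$, and rotate so that the arc is $B=\{1,\ldots,k\}$. Let $h$ be the height function with $h(0)=0$ and $\nabla h=\bY$. We construct a weight $w$, depending only on the entries of $\bX$ and $\bY$ at the sites in $[-b^{-2},0]$, such that
\be\label{eq:weight}
0\le w\le C,\qquad \E[w\mid\bY]=1,\qquad \bigl\|\E[fw\mid\bY']\bigr\|_p\le CK^{-\nu}.
\ee

\medskip\noindent\textbf{Step 1: the weight.}
Put $Q=K^{-1/4}b^{-1}$, so that $Q\ge K^{1/4}\sqrt\ell$ and $b\ell\le K^{-3/4}Q$. Define
\[
\mathcal E:=\bigl\{h(-m)+X_{-m}+\cdots+X_0\ge3Q\text{ for some }0\le m\le b^{-2}\bigr\}.
\]
On this event the new height passes far above $h$ on $B$. Let $m_0<\cdots<m_{r-1}$ be the numbers $4^j\lceil Q^2\rceil$ that are at most $b^{-2}$, so that $r\ge c\log K$. Put $U_j=m_j^{-1/2}(\E h(-m_j)-h(-m_j))$. Call $\bY$ \emph{good} if $U_j\le u$ for some $j$, where $u$ is a constant.

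The sum $\sum_jU_j$ is a linear combination of the centered entries of $\bY$. Its coefficients are at most $2/Q$, and their squares sum to at most $Cr$. Hence $\E\exp(\sum_jU_j)\le e^{Cr}$, and
\[
\Prob(\bY\text{ is not good})\le e^{(C-u)r}\le K^{-\nu'}
\]
for a suitable $u=u(\nu')$. Suppose that $U_j\le u$. The mean of $h(-m_j)+X_{-m_j}+\cdots+X_0$ is at least $-C(1+bm_j)\ge-C\sqrt{m_j}$, and $Q\le\sqrt{m_j}$. So $\mathcal E$ occurs if $X_{-m_j}+\cdots+X_0$ exceeds its mean by $(u+C)\sqrt{m_j}$. Since $m_j\ge\sqrt K$ is large, the central limit theorem gives $\Prob(\mathcal E\mid\bY)\ge c$. Set $w=\mathbf 1_{\mathcal E}/\Prob(\mathcal E\mid\bY)$ if $\bY$ is good, and $w=1$ otherwise. The first two properties in \eqref{eq:weight} hold.

\medskip\noindent\textbf{Step 2: the third property.}
On the event $\Omega=\{\vs(\bX)<\vs(\bY)\}$, define $g$ by $e^g=e^hH(\bX)$. By Lemma \ref{lem:action}, $\nabla g=\bY'$. Moreover,
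\be\label{eq:Xfromg}
X_i=g(i)-\log\bigl(e^{g(i-1)}+e^{h(i)}\bigr),\qquad g(i+N)=g(i)+\vs(\bY).
\ee
For fixed $h$, these equations define a bijection between the vectors $(g(1),\ldots,g(N))\in\R^N$ and the columns with $\vs(\bX)<\vs(\bY)$. We have $\partial X_i/\partial g(i-1)=-e^{X_i+g(i-1)-g(i)}$, so the Jacobian is $1-e^{\vs(\bX)-\vs(\bY)}$. Thus, given $h$, the restriction to $\Omega$ of the law of $g$ has density
\[
\pi(h,g)=\bigl(1-e^{\vs(\bX)-\vs(\bY)}\bigr)\prod_{i\in\ZN}\frac{\exp\bigl(-(\rho+b)X_i-e^{-X_i}\bigr)}{\Gamma(\rho+b)},
\]
where $\bX$ is given by \eqref{eq:Xfromg}.

Let $\tilde h$ be obtained from $h$ by resampling the increments in $B$ conditionally on their sum. Then $h$ and $\tilde h$ are exchangeable, and they differ only at the sites $1,\ldots,k-1$ modulo $N$. Regarded as functions of $(h,g)$, neither $w$ nor $\bY'$ changes when $h$ is replaced by $\tilde h$. Let $|G|\le1$. Since $\E[f\mid\tilde h]=0$,
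\[
\E\bigl[fwG(\bY');\Omega\bigr]=\E\int fwG\,\bigl(\pi(h,g)-\pi(\tilde h,g)\bigr)\,dg .
\]
Put $\Delta=\int w\,|\pi(h,g)-\pi(\tilde h,g)|\,dg$, which is at most $C$. By the Cauchy--Schwarz inequality and exchangeability,
\be\label{eq:Delta}
\bigl\|\E[fw\mid\bY']\bigr\|_1\le C(\E\Delta)^{1/2}+C\Prob(\Omega^c)^{1/2},\qquad \E\Delta=2\,\E\Bigl[w\Bigl(1-\frac{\pi(\tilde h,g)}{\pi(h,g)}\Bigr)_+;\Omega\Bigr].
\ee
Let $\mathcal T$ be the event that all of the following hold:
\begin{itemize}
\item $\bY$ is good, and $\vs(\bY)-\vs(\bX)\ge1$;
\item the centered partial sums of $\bX$, $\nabla h$, and $\nabla\tilde h$ over $B$ are at most $Q/2$ in absolute value;
\item $\sum_{i\in B}e^{-X_i}\le e^{Q/2}$.
\end{itemize}
The mean of $\vs(\bY)-\vs(\bX)$ is at least $cNb\ge c\sqrt{KN}$, and $Q\ge K^{1/4}\sqrt\ell$. So \eqref{eq:burk} and the inequalities of Doob and Markov give $\Prob(\mathcal T^c)\le CK^{-\nu'}$.

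On $\mathcal T\cap\{w\ne0\}$ the event $\mathcal E$ occurs, so $g(0)\ge3Q$. For $i\in B$ we then have
\[
g(i-1)-h(i)\ge g(0)+X_1+\cdots+X_{i-1}-h(i)\ge2Q-C(1+b\ell)\ge Q,
\]
and the same holds for $\tilde h$. By \eqref{eq:Xfromg}, replacing $h$ by $\tilde h$ changes $X_i$ by at most $e^{-Q}$ for $i\in B$, and it leaves the other entries unchanged. Therefore $|\log\pi(\tilde h,g)-\log\pi(h,g)|\le Ce^{-Q}(\ell+e^{Q/2})\le Ce^{-Q/2}$. Now \eqref{eq:Delta} gives $\|\E[fw\mid\bY']\|_1\le CK^{-\nu'/2}$. Interpolating with $\|fw\|_{2p}\le C$ completes the proof of \eqref{eq:weight}.

\medskip\noindent\textbf{Step 3: two martingales.}
Put $F_l=\int\varphi f_{l,x}\,dx$ and $F_l'=\int\varphi f_{l,x}w_{l,x}\,dx$. By Lemma \ref{lem:range}, both have $L^p$ norm at most $C/(b\sqrt N)$. Write
\[
F_l=(F_l-F_l')+\bigl(F_l'-\E[F_l'\mid\bY_{l+1}]\bigr)+\E[F_l'\mid\bY_{l+1}].
\]
The first terms are martingale differences, because $\E[w_{l,x}\mid\bY_l]=1$. The second terms are martingale differences in the reverse order, for the decreasing filtration $\sigma(\bY_l,\bX_l,\bX_{l+1},\ldots)$. The third term has norm at most $CK^{-\nu}$. Summing over $l$ and using \eqref{eq:burk} proves the proposition.
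\end{proof}

\section{The exchange estimate}\label{sec:exchange}

The following theorem is the main estimate of the paper. Its constants do not depend on $N$ or on the scales.

\begin{theorem}\label{thm:exchange}
Fix $p\ge2$ and $t_0>0$. Consider an array of columns, or a Brownian array, with scales $1\le a_1\le a_2$. Let $0\le t\le t_0$ and $n_j=\lfloor a_j^3t\rfloor$. Then, for all $x\in\R$,
\begin{align}
\|\fh(n_1\bfe_1,x)-\fh(n_2\bfe_2,x)\|_p&\le Ca_1^{-1/8},\label{eq:exchange}\\
\|\fh(n_1\bfe_1,x)-\fh(0,x)\|_p&\le Ct^{1/8}.\label{eq:time}
\end{align}
\end{theorem}

By Section \ref{sec:lines} and Fatou's lemma, it suffices to treat arrays of columns. For a random function $G$ on $\R$, let $\|G\|_*$ be the supremum of $\|\int\varphi G\|_p$ over test functions $\varphi$. Let
\[
\omega(a,t):=\sup\|\fh(n\bfe,\cdot)-\fh(0,\cdot)\|_*,
\]
where the supremum is over directions $\bfe$ of scale $a'\in[1,a]$ and over $n\le(a')^3t$. By stationarity, the same bound holds for increments that start from any point $\bn$ of an array.

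Throughout this section, $\epsilon=1/200$. With a scale $a$ we associate
\[
K=a^\epsilon,\qquad R=\lceil KN/a^2\rceil .
\]
If the scale of $b$ lies in $[a,2a]$, then $Rb^2\asymp K$ and $\eta b\asymp a$, and $d_R(y)$ depends only on the sites within distance $CR$ of $y$. For a direction $\bfe$ with such a scale, \eqref{eq:step} and Lemmas \ref{lem:one} and \ref{lem:range} give
\be\label{eq:trivial}
\|\fh(\bn+\bfe,\cdot)-\fh(\bn,\cdot)\|_*\le CKa^{-2},\qquad\text{and hence}\qquad\omega(a,t)\le Ca^{1+\epsilon}t .
\ee
For bounded $a$, where $R$ may exceed $N$, this follows directly from $\|d_N\|_p\le C/b$.

\subsection{Comparable scales}

\begin{proposition}\label{prop:compare}
Let $1\le a=a_1\le a_2\le2a$, $t\ge0$, and $n_j=\lfloor a_j^3t\rfloor$. For every $\delta\in(0,1]$,
\[
\|\fh(n_1\bfe_1,\cdot)-\fh(n_2\bfe_2,\cdot)\|_*\le Ca^{3\epsilon}\Bigl(\omega(2a,\delta)+\frac t{\sqrt{a\delta}}+\frac1{a^2}\Bigr).
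\]
\end{proposition}

\begin{proof}
For bounded $a$ this follows from \eqref{eq:trivial}, so we assume that $a$ is large.

\medskip\noindent\textbf{Step 1: a local function.}
Let $d^1_R$ and $d^2_R$ be the increments of Section \ref{sec:averaging} for the two directions. For $y\in\R$, define a function of the column $\bY$ by
\[
f:=\eta^{-1}\bigl(a_1^3\,\E[d_R^1(y)\mid\bY]-a_2^3\,\E[d_R^2(y)\mid\bY]\bigr).
\]
It depends on an arc $B_0$ around $y$ with $\ell_0\asymp R$ sites, and $\|f\|_{2p}\le Ca^2$. By \eqref{eq:constants} and \eqref{eq:scale}, $a_1^3\kappa_{b_1}=a_2^3\kappa_{b_2}$. So the quadratic terms in \eqref{eq:mean} cancel.

Let $S_0$ be the sum of the entries in $B_0$, and let $\zeta=(S_0-\E S_0)/\sqrt{\ell_0}$. For $\theta=u/\sqrt{\ell_0}$, the density of these entries under $\E_\theta$ with respect to $\E$ is proportional to $e^{u\zeta}$. Thus \eqref{eq:mean} gives
\[
\bigl|\E[fe^{u\zeta}]\bigr|\le Ca^2\bigl(|u|^3+e^{-cK}\bigr)\qquad\text{for }|u|\le1 .
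\]
By Taylor's theorem, the same bound holds with $1+u\zeta+u^2\zeta^2/2$ in place of $e^{u\zeta}$. Taking $u=0$ and $u=\pm e^{-cK/3}$, we find that $|\E[f\zeta^k]|\le Ca^2e^{-cK/3}$ for $k=0,1,2$. The Gram matrix of $1,\zeta,\zeta^2$ is close to that of a Gaussian variable, because $\ell_0$ is large. Let $f_0$ be $f$ minus its orthogonal projection on the span of $1,\zeta,\zeta^2$. Then $\|f-f_0\|_{2p}\le Ca^{-1}$.

Let $B_0\subset B_1\subset\cdots$ be arcs with $\ell_j=4^j\ell_0$ sites, and let $S_j$ be the sum of the entries in $B_j$. Put $b_j'=(K\ell_j)^{-1/2}$. The scale of $b'_j$ is
\[
a_j'\asymp\frac a{2^jK}.
\]
Let $J$ be the largest $j$ with $a_j'\ge a^{1/4}$. Then $1\le J\le C\log a$, $a_J'\asymp a^{1/4}$, and $\ell_J\le N$. For $1\le j\le J$, put $f_j=\E[f_0\mid S_j]$. By Lemma \ref{lem:ensembles}, $\|f_j\|_{2p}\le Ca^28^{-j}$. Since $f_0$ and $S_{j-1}$ are jointly independent of $S_j-S_{j-1}$, we have $\E[f_{j-1}-f_j\mid S_j]=0$. Finally,
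\be\label{eq:decomp}
f=(f-f_0)+\sum_{j=1}^J(f_{j-1}-f_j)+f_J .
\ee

\medskip\noindent\textbf{Step 2: averaging over a box.}
Add to the array $J$ directions $\bfe_1',\ldots,\bfe_J'$ of types $b_1',\ldots,b_J'$. By the uniqueness in Lemma \ref{lem:array}, this does not change the law of the original array. Let $\Lambda\subset\Z_{\ge0}^{J+2}$ be the box with a corner at $0$ that has $L_i=\lceil a_i^3\delta\rceil$ points in direction $\bfe_i$ and $L_j'=\lceil(a_j')^3\delta\rceil$ points in direction $\bfe_j'$. Fix a test function $\varphi$, and put
\[
F(\bn):=\frac1{|\Lambda|}\sum_{\mathbf m\in\Lambda}\int\varphi(x)\,\fh(\bn+\mathbf m,x)\,dx,\qquad \partial_iF(\bn):=F(\bn+\bfe_i)-F(\bn).
\]
Moving in one direction at a time, we see that
\be\label{eq:smooth}
\Bigl\|F(\bn)-\int\varphi(x)\fh(\bn,x)\,dx\Bigr\|_p\le(J+2)\,\omega(2a,\delta).
\ee
We claim that, for every $\bn$,
\be\label{eq:null}
\bigl\|a_1^3\,\partial_1F(\bn)-a_2^3\,\partial_2F(\bn)\bigr\|_p\le CK^3(a\delta)^{-1/2}.
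\ee

To prove this, express $a_i^3\partial_iF$ through \eqref{eq:step} and replace $d_N^i$ by $d_R^i$. By Lemma \ref{lem:one}, this costs at most $Ca^2e^{-cK}$. Next, replace $d^i_R$ by $\E[d^i_R\mid\bY]$. Along each lattice line in direction $\bfe_i$, the errors of this replacement are martingale differences. By Lemma \ref{lem:range} and \eqref{eq:burk}, they contribute at most
\[
Ca^2\sqrt{R/N}\,L_i^{-1/2}\le CK(a\delta)^{-1/2}.
\]
What remains is the average over $\mathbf m\in\Lambda$ of $\int\varphi f\,dx$, where $f$ is evaluated at $\bY=\nabla h_{\bn+\mathbf m}$ and at the point $y$ given by \eqref{eq:fh}. We treat the terms of \eqref{eq:decomp} separately. The first contributes at most $Ca^{-1}$. By Lemma \ref{lem:range}, the last contributes at most
\[
Ca^28^{-J}\sqrt{\ell_J/N}\le Ca^2\Bigl(\frac{Ka_J'}a\Bigr)^3\frac1{a_J'}\le CK^3a^{-1/2}.
\]
For the term $f_{j-1}-f_j$, we split $\Lambda$ into lattice lines in direction $\bfe_j'$ and apply Proposition \ref{prop:erase} on each of them, with $\ell=\ell_j$, $b=b_j'$, and $\nu=3/\epsilon$. Its hypothesis holds because $N(b_j')^2\ge ca^{1/2}\ge K$. The contribution of this term is at most
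\[
Ca^28^{-j}\Bigl(\frac1{(a_j')^{5/2}\sqrt\delta}+a^{-3}\Bigr)\le CK^{5/2}\,2^{-j/2}(a\delta)^{-1/2}.
\]
Summing over $j$ proves \eqref{eq:null}.

\medskip\noindent\textbf{Step 3: summation by parts.}
Join $n_1\bfe_1$ to $n_2\bfe_2$ by a lattice path $\bn_0,\ldots,\bn_r$ with steps $-\bfe_1$ and $\bfe_2$ that stays within a bounded distance of the straight segment. Then $r\le Ca^3t$. For $\bn_k=(m_1,m_2)$, put $u_k=m_1a_1^{-3}+m_2a_2^{-3}-t$, so that $|u_k|\le Ca^{-3}$. Let $G_k$ be the value of $a_1^3\partial_1F$ at the coordinatewise minimum of $\bn_k$ and $\bn_{k+1}$. For a step $-\bfe_1$ we have $F(\bn_{k+1})-F(\bn_k)=(u_{k+1}-u_k)G_k$ exactly, and for a step $\bfe_2$ we use \eqref{eq:null}. This gives
\[
\Bigl\|F(\bn_r)-F(\bn_0)-\sum_{k<r}(u_{k+1}-u_k)G_k\Bigr\|_p\le CK^3t(a\delta)^{-1/2}.
\]
By \eqref{eq:trivial}, $\|G_k\|_p\le CKa$. Shifting $\Lambda$ by $\bfe_i$ changes a fraction $1/L_i$ of its points, so $\|G_k-G_{k-1}\|_p\le CKa/L_1\le CK(a\delta)^{-1/2}$. After summation by parts, the sum above has norm at most $CK\bigl(a^{-2}+t(a\delta)^{-1/2}\bigr)$. Together with \eqref{eq:smooth}, this proves the proposition.
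\end{proof}

\subsection{Proof of Theorem \ref{thm:exchange}}
We use Proposition \ref{prop:compare} twice. The first use improves \eqref{eq:trivial} to
\be\label{eq:kpz}
\omega(a,t)\le Ca^{4\epsilon}t^{2/3}\qquad\text{for }0<t\le1 .
\ee
For directions of scale at most $2t^{-1/3}$, the required bound follows from \eqref{eq:trivial}. A direction of larger scale $2\alpha$ can be compared with one of scale $\alpha\ge t^{-1/3}$. Apply Proposition \ref{prop:compare}, at any time up to $t$, with $\delta=t^{2/3}/\alpha$, and bound $\omega(2\alpha,\delta)$ by \eqref{eq:trivial}. The error is at most $C\alpha^{4\epsilon}t^{2/3}$. We halve the scale until it is at most $2t^{-1/3}$. The errors form a geometric series, and \eqref{eq:kpz} follows.

Now apply Proposition \ref{prop:compare} with $\delta=a^{-3/7}$, and bound $\omega(2a,\delta)$ by \eqref{eq:kpz}. For $t\le t_0$, the error is at most $Ca^{7\epsilon-2/7}\le Ca^{-1/4}$. For arbitrary $a_1\le a_2$, we add to the array directions of the intermediate scales $2a_1,4a_1,\ldots$ and sum the errors. This gives
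\be\label{eq:weak1}
\|\fh(n_1\bfe_1,\cdot)-\fh(n_2\bfe_2,\cdot)\|_*\le Ca_1^{-1/4}.
\ee
For $t\le1$, we use \eqref{eq:kpz} for scales up to $1/t$, and we use \eqref{eq:weak1} to compare larger scales with the scale $1/t$. We obtain
\be\label{eq:weak2}
\omega(a,t)\le Ct^{1/4}\qquad\text{for all }a .
\ee
By the triangle inequality, this extends to $t\le t_0$.

Finally, let $G$ be either of the differences in Theorem \ref{thm:exchange}. Testing against $r^{-1/2}\mathbf 1_{[x,x+r]}$ and using \eqref{eq:space}, we get $\|G(x)\|_p\le r^{-1/2}\|G\|_*+Cr^{1/2}$ for all $r\in(0,1]$. The choices $r=a_1^{-1/4}$ and $r=\min(t^{1/4},1)$ turn \eqref{eq:weak1} and \eqref{eq:weak2} into \eqref{eq:exchange} and \eqref{eq:time}. \qed

\section{Tightness}\label{sec:tight}

In this section, $\Lcal_k$ denotes either $\Lcal_{N_k}$ with $N_k\to\infty$ or $\Lcal^{a_k}$ with $a_k\to\infty$. Both models have the following standard properties. They are periodic. Their laws are invariant under a half-turn of the environment, which exchanges the roles of $(x,s)$ and $(y,t)$. They satisfy the composition law up to an error $o(1)$ on compact sets; for $\Lcal_N$, the error is $O(\eta^{-1}\log N)$. Lastly, switching paths at a crossing gives the quadrangle inequality for every kernel $\Kcal=(\Lcal_k)_{s,t}$:
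\be\label{eq:quad}
\Kcal(x,y')+\Kcal(x',y)\le\Kcal(x,y)+\Kcal(x',y')\qquad\text{for }x\le x',\ y\le y' .
\ee

The columns or lines that define $\Lcal_k$ form an array with one direction. Let $\fh_k(t,x)$ be its rescaled height after $\lfloor t/\tau_b\rfloor$ or $\lfloor a_k^3t\rfloor$ steps. For $\vartheta\in\R$, define $\fh_k^\vartheta$ by the same formula, with the same centering, from a tilted initial condition. For lines, this is a Brownian line with drift $\vartheta$. For columns, it has $\LIG(\rho-\theta)$ increments with $\theta=\vartheta/(2\eta)$. Put $\mu(r)=r^{1/9}+r$.

\begin{lemma}\label{lem:stationary}
For all $t_0,\varepsilon>0$ there is a constant $\Xi$ with the following property. For each $\vartheta\in\R$ and all large $k$, with probability at least $1-\varepsilon$, we have, uniformly over $0\le s\le t\le t_0$ and $x,y\in\R$,
\begin{gather}
\fh_k^\vartheta(t,y)=\sup_{z}\bigl(\fh^\vartheta_k(s,z)+\Lcal_k(z,s;y,t)\bigr)+o(1),\label{eq:var}\\
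\Bigl|\fh_k^\vartheta(t,y)-\fh_k^\vartheta(s,x)-\vartheta(y-x)-\frac{\vartheta^2}4(t-s)\Bigr|\le\Xi\,\mu\bigl(|y-x|+(1+|\vartheta|)(t-s)\bigr)+o(1).\label{eq:shape}
\end{gather}
Here $o(1)$ refers to $k\to\infty$ with $\vartheta$ fixed.
\end{lemma}

\begin{proof}
For lines, with probability tending to one, the initial slope exceeds the slopes of all the lines used. Then the constraint $x\ge y-1$ in the definition of $\circledast$ can be dropped, and \eqref{eq:var} holds with no error. For columns, with probability tending to one, $\vs(\nabla h_0)-\vs(\bX)\ge cN$ for all the columns used. Lemma \ref{lem:action}\ref{it:geom} then shows that $h_n(j)\ge\max_i(h_m(i)+\log Z_{m,n}(i,j))-o(1)$. By \eqref{eq:action}, at most $nN+1$ values of $i$ contribute to $h_n(j)$, so the reverse inequality holds up to $\log(nN+1)$. The interpolation errors are $O(\log N)$ with probability tending to one. Dividing by $\eta$ gives \eqref{eq:var}.

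By \eqref{eq:space}, \eqref{eq:time}, stationarity, and Kolmogorov's criterion, the linear interpolation in time of $\fh_k$ has a $\frac19$-H\"older norm on $[0,t_0]\times[0,1]$ that is bounded in $L^2$. Together with periodicity, this proves \eqref{eq:shape} for $\vartheta=0$.

The tilted model is an untilted model with other parameters. For columns, these are $(\rho-\theta,b+\theta)$. For lines, we subtract $\vartheta x$ from the initial condition and from every line, which replaces $a_k$ by $a_k+\vartheta/2$. Let $\tilde\fh_k$ be the rescaled height for the new parameters. We compare the two centerings, using \eqref{eq:taylor} and $\partial_\theta\bigl(\psi'(b+\theta)/\psi'(\rho-\theta)\bigr)|_{\theta=0}=-2\kappa_b/\psi'(\rho)$ in the case of columns. The result is
\[
\fh^\vartheta_k(t,x)=\vartheta x+\frac{\vartheta^2t}4+\tilde\fh_k\Bigl(t,x+\frac{\vartheta t}2\Bigr)+o(1)
\]
in probability, uniformly on compact sets. The bound on the H\"older norm of $\tilde\fh_k$ is uniform in the parameters. Using periodicity again, we obtain \eqref{eq:shape} with $\Xi$ independent of $\vartheta$.
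\end{proof}

Call $\Kcal:\R^2\to\R$ a \emph{periodic kernel} if it is continuous, $\Kcal(x+1,y+1)=\Kcal(x,y)$, \eqref{eq:quad} holds, and $\Kcal(x,y)+A|x-y|$ is bounded above for every $A$.

\begin{proposition}\label{prop:tight}
Every subsequence of $(\Lcal_k,\fh_k)$ has a further subsequence that converges in distribution, uniformly on compact sets. Any limit $(\Lcal',\fh')$ is continuous, and the $\Lcal'_{s,t}$ are periodic kernels that satisfy Items \ref{it:indep} and \ref{it:comp} of Theorem \ref{thm:construction}. The law of $\Lcal'$ is invariant under shifts of space and forward shifts of time. Moreover, $h=\fh'(0,\cdot)$ is a Brownian line with drift $0$ that is independent of $\Lcal'$, and $\fh'(t,\cdot)=h\star\Lcal'_{0,t}$.
\end{proposition}

\begin{proof}
Fix $t_0$ and $\varepsilon$, and let $\Xi$ be as in Lemma \ref{lem:stationary}. Each step below uses the lemma for a bounded number of values of $\vartheta$, which are chosen after $\Xi$. So each conclusion holds with probability at least $1-C\varepsilon$ for large $k$.

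\medskip\noindent\textbf{Upper bound.} Applying \eqref{eq:var} and \eqref{eq:shape} with $\pm\vartheta$, where $\vartheta>0$, gives
\be\label{eq:upper}
\Lcal_k(x,s;y,t)\le-\vartheta|y-x|+\frac{\vartheta^2}4(t-s)+\Xi\,\mu\bigl(|y-x|+(1+\vartheta)(t-s)\bigr)+o(1).
\ee
In particular, for every $A$, the function $\Lcal_k+A|x-y|$ is bounded above for $t\le t_0$, uniformly in $k$.

\medskip\noindent\textbf{Continuity in space.} Let $|x|,|y|,|y'|\le A$, $y\le y'$, and $t-s\ge1/A$. By \eqref{eq:shape} and the upper bound, there is a constant $C'$ that does not depend on $\vartheta>0$ such that, for all $z\le A$,
\[
\fh_k^\vartheta(s,z)+\Lcal_k(z,s;y,t)-\fh_k^\vartheta(t,y)\le C'(1+\vartheta)-\frac{\vartheta^2}{4A}+o(1).
\]
Choose $\vartheta$ so that the right side is less than $-1$. Then the supremum in \eqref{eq:var} can be restricted to $z>A\ge x$. By \eqref{eq:quad},
\[
\Lcal_k(x,s;y',t)-\Lcal_k(x,s;y,t)\le\fh_k^\vartheta(t,y')-\fh^\vartheta_k(t,y)+o(1).
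\]
The same argument with $-\vartheta$ gives a lower bound. So $\Lcal_k$ is asymptotically equicontinuous in $y$ on compact sets. By the half-turn symmetry, the same is true in $x$.

\medskip\noindent\textbf{Lower bound.} By \eqref{eq:var} and \eqref{eq:shape} with $\vartheta=0$, for all $y$ and $s\le t$ there is a point $z$ with
\be\label{eq:lower}
\Lcal_k(z,s;y,t)\ge-\Xi\,\mu(|y-z|+t-s)-o(1).
\ee
By \eqref{eq:upper}, $|y-z|$ is bounded. With the continuity in space, this shows that $\Lcal_k$ is bounded below on compact subsets of $\R^4_\uparrow$.

\medskip\noindent\textbf{Continuity in time.} Given $A$, choose $\vartheta$ large in \eqref{eq:upper}. For all sufficiently close times $t\le t'$, we get $\Lcal_k(z,t;y,t')\le A^{-1}-A|y-z|+o(1)$ for all $y,z$. When $A$ is large, this forces the point $z$ given by \eqref{eq:lower} for these times to be close to $y$, and then $\Lcal_k(z,t;y,t')$ is close to $0$. Now use the composition law at time $t$. Since $\Lcal_k(x,s;\cdot,t)$ is bounded above, locally bounded below, and asymptotically equicontinuous, $\Lcal_k(x,s;y,t')$ is close to $\Lcal_k(x,s;y,t)$, uniformly on compact sets. The half-turn symmetry gives the same statement in $s$.

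\medskip
These bounds give tightness, with continuous limits. The upper bound confines the suprema in the composition law and in \eqref{eq:var} to compact sets, so both identities pass to the limit. The remaining properties hold for $\Lcal_k$, up to rounding of the arguments, and they are preserved in the limit.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We first show that a periodic kernel is determined by its action on a Brownian line.

\begin{lemma}\label{lem:determine}
Let $\Kcal,\Kcal'$ be random periodic kernels, and let $h$ be a Brownian line that is independent of the pair. If $h\star\Kcal=h\star\Kcal'$ almost surely, then $\Kcal=\Kcal'$ almost surely.
\end{lemma}

\begin{proof}
The map $f\mapsto(f\star\Kcal)(y)$ is continuous on lines, and the law of $h$ has full support. So, almost surely, $f\star\Kcal=f\star\Kcal'$ for all lines $f$. Take $f(z)=\vartheta z-A\operatorname{dist}(z,x+\Z)$, up to an additive constant, and let $A\to\infty$. We find that $\max_{m\in\Z}(\Kcal(x+m,y)+\vartheta m)$ is the same for $\Kcal$ and $\Kcal'$, for every $\vartheta$. By periodicity and \eqref{eq:quad},
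\[
\Kcal(x+1,y)+\Kcal(x-1,y)=\Kcal(x+1,y)+\Kcal(x,y+1)\le2\Kcal(x,y).
\]
Thus $m\mapsto\Kcal(x+m,y)$ is concave, and it is determined by its Legendre transform.
\end{proof}

\subsection{Proof of Theorem \ref{thm:construction}}

\subsubsection{Convergence in probability}
Consider two-dimensional Brownian arrays with scales $a,a'\to\infty$. The lines on the two axes define two landscapes by \eqref{eq:La}. We claim that their difference tends to $0$ in probability, uniformly on compact sets.

Fix $\delta>0$, and cut the array into rectangles with corners $(\lfloor a^3i\delta\rfloor,\lfloor(a')^3j\delta\rfloor)$ for $i,j\ge0$. Each side of a rectangle has a last-passage kernel, centered as in the definition of $\fh$. By Proposition \ref{prop:tight}, the kernels of the bottom and left sides of a rectangle have subsequential joint limits $(\Kcal,\Kcal')$, and a discrepancy of one line from rounding does not affect them. By \eqref{eq:exchange}, $h\star\Kcal=h\star\Kcal'$ for a Brownian line $h$ independent of the pair. By Lemma \ref{lem:determine}, the difference of these two kernels tends to $0$ in probability.

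For a line $f$, put $f^*(x)=-f(-x)$. It follows from \eqref{eq:pitman} that $\Pcal(g^*,f^*)=(D(f,g)^*,T(f,g)^*)$. So turning a rectangle by a half-turn and applying $*$ to its lines gives a Brownian array again. Hence the difference between the kernels of the top and right sides also tends to $0$. Applying these two facts alternately along an antidiagonal of rectangles, we connect the $i$th segment of one axis to the $i$th segment of the other. Thus, in any subsequential joint limit, the two landscapes have the same kernels on all the intervals $[i\delta,(i+1)\delta]$. This holds for every rational $\delta$, so the limits are equal by composition and continuity. This proves the claim.

Now let $1\le a\le a'$. Let $\bs'$ be a sequence of independent Gaussian variables with mean $-2a$ and variance $2$, independent of $W$. By Lemma \ref{lem:sides}, each of $W^a$ and $W^{a'}$ forms with $\Scal^{\bs'}W$ the two axes of a Brownian array. By the claim, $\Lcal^a-\Lcal^{a'}\to0$ in probability as $a,a'\to\infty$. So $\Lcal^a$ converges in probability to a limit $\Lcal$. Proposition \ref{prop:tight} gives continuity, periodicity, shift invariance, and Items \ref{it:indep} and \ref{it:comp}.

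\subsubsection{Proof of Item \ref{it:rate}}
Let $\fh^a$ be the rescaled height for the lines $W^a$, started from $h$. By Proposition \ref{prop:tight}, $\fh^a(t,\cdot)$ converges in probability to $h\star\Lcal_{0,t}$, and stationarity gives the first assertion. Applying \eqref{eq:exchange} to the two arrays of the previous paragraph, we get $\|\fh^a(t,y)-\fh^{a'}(t,y)\|_p\le Ca^{-1/8}$ for every $p$. Let $a'\to\infty$, and use Fatou's lemma and Markov's inequality. It remains to note that $\fh^a(t,\cdot)=h\star\Lcal^a_{0,t}$ unless one of the first $a^3t$ lines has slope at least $\vs(h)$. That event has probability at most $Ca^3e^{-ca^2}$.

\subsubsection{Proof of Item \ref{it:local}}
We describe last-passage paths in the coordinates of \eqref{eq:La}, and we center their weights in the same way. In these coordinates a path moves continuously along each line, and it moves by $1/(2a^2)$ when it changes lines. Cutting a path in the middle of a line changes the total centering by $1/a$, which is negligible below.

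Let $I=[x_-,x_+]$, and choose $r>0$ with $x_+-x_-+8r<1$. Choose finitely many intervals $J$ of length less than $1$, among them $J_0=[x_--4r,x_++4r]$, such that every interval of length $3r$ is contained modulo $1$ in one of them. For large $a$, the strip over $J$ contains less than one period of each line. So for each $J$ there is a non-periodic Brownian environment, with landscape $\Lcal^{a,J}$, that agrees with $W^a$ on this strip. Put $\zeta=r^2/(20\delta)$. Let $\mathcal A$ be the event that
\[
\Bigl|\Lcal^{a,J}(x,s;y,t)+\frac{(x-y)^2}{t-s}\Bigr|\le\zeta
\]
for all $J$, all $x,y\in J$, and all $s,t\in[0,2\delta]$ with $t-s\ge\delta$. By Theorem \ref{thm:DOV}, $\limsup_{a\to\infty}\Prob(\mathcal A^c)\le Ce^{-c\delta^{-3/2}}$. On $\mathcal A$, for $x,y\in J$ and $s\le t\le\delta$, superadditivity gives
\be\label{eq:piece}
\Lcal^{a,J}(x,s;y,t)\le\Lcal^{a,J}(x,s;y,2\delta)-\Lcal^{a,J}(y,t;y,2\delta)\le2\zeta-\frac{(x-y)^2}{2\delta}.
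\ee
The right side is at most $-8\zeta$ when $|x-y|\ge r$.

Let $z$ be $x_--2r$ or $x_++2r$, and consider paths from $(z,0)$ to $(z,\delta)$. In the environment of $J_0$, the optimal weight is at least $-\zeta$, so by \eqref{eq:piece} an optimal path stays within distance $r$ of $z$. This path has the same weight in $W^a$. Now take any path in $W^a$ that goes a distance $r$ from $z$, and cut it each time it has moved by $r$ since the previous cut. Each piece lies in one of the strips, modulo $1$. By \eqref{eq:piece}, the weight of the path is at most $-5\zeta$. So the path found above is optimal in both environments.

We now have two paths that are optimal in both environments, that lie in the strip over $J_0$, and that enclose $I\times[0,\delta]$. Any two points of $I\times[0,\delta]$ are joined by an optimal path that stays between them. Hence, on $\mathcal A$, $\Lcal^a=\Lcal^{a,J_0}$ for all $x,y\in I$ and $s<t\le\delta$. Taking a subsequential joint limit as $a\to\infty$ gives the coupling. \qed

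\begin{remark}\label{rem:cylinder}
Items \ref{it:indep} and \ref{it:comp} pass directly to the cylinder version $\max_m\Lcal(x,s;y+m,t)$. So does Item \ref{it:local}, when $I$ has length less than $1/2$. Indeed, fix a small $c'>0$. By Item \ref{it:local} and Theorem \ref{thm:DOV}, outside an event of probability $Ce^{-c\delta^{-3/2}}$, we have $|\Lcal_{s,t}(x,y)+(x-y)^2/(t-s)|\le c'/\delta$ for all $|x-y|\le3/4$ and $t\le\delta$. By \eqref{eq:quad}, $\Lcal_{s,t}(x,y)\le\Lcal_{s,t}(x,z)+\Lcal_{s,t}(z,y)-\Lcal_{s,t}(z,z)$ for $z$ between $x$ and $y$. These bounds show that $m=0$ does better than $m=\pm1$ for $x,y\in I$. By the concavity in the proof of Lemma \ref{lem:determine}, $m=0$ is optimal.
\end{remark}

\subsection{Proof of Theorem \ref{thm:polymer}}
Let $\Lcal'$ be a subsequential limit of $\Lcal_N$, as in Proposition \ref{prop:tight}. Both $\Lcal'$ and $\Lcal$ are continuous and stationary, have independent increments, and satisfy the composition law. So it suffices to show that $\Lcal'_{0,t}$ and $\Lcal_{0,t}$ have the same law for each $t>0$.

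Fix $a\ge1$. For large $N$, place the columns of the polymer on one axis of a two-dimensional array whose other direction has scale $a$. Let $N\to\infty$ along a further subsequence. By Section \ref{sec:lines}, the first $\lfloor a^3t\rfloor$ columns on the other axis converge to independent Brownian lines with drift $-2a$. We obtain a coupling of $\Lcal'_{0,t}$ with these lines, together with a Brownian line $h$ that is independent of both. Let $\fh^a$ be the rescaled height for these lines, started from $h$. By \eqref{eq:exchange}, Proposition \ref{prop:tight}, and Fatou's lemma,
\[
\bigl\|(h\star\Lcal'_{0,t})(y)-\fh^a(t,y)\bigr\|_2\le Ca^{-1/8}\qquad\text{for all }y\in\R .
\]
Now let $a\to\infty$ along a subsequence. By Proposition \ref{prop:tight} and Theorem \ref{thm:construction}, we obtain a coupling of $\Lcal'_{0,t}$ and $\Lcal_{0,t}$ such that $h\star\Lcal'_{0,t}=h\star\Lcal_{0,t}$ for a Brownian line $h$ that is independent of the pair. By Lemma \ref{lem:determine}, the two kernels are equal. \qed

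\appendix

\section{Results quoted from earlier work}\label{sec:inputs}

For columns $\bX,\bX'\in\R^{\ZN}$, extended periodically, put $U_l=X_{l+1}-X_l'$. The discrete periodic Pitman transform $\Pcal=(T,D)$ of \cite[Section 1.1]{EKL} is given by
\be\label{eq:discrete}
D_i(\bX,\bX')=X_{i+1}+\log\frac{\sum_{j=i}^{i+N-1}e^{U_{i+1}+\cdots+U_j}}{\sum_{j=i-1}^{i+N-2}e^{U_i+\cdots+U_j}},\qquad T_i(\bX,\bX')=X_i+X_i'-D_i(\bX,\bX'),
\ee
where empty sums are $0$. The formula for $T$ is \cite[Lemma 2.2(i)]{EKL}. Let $H(\bX)$ be the $\Z\times\Z$ matrix with entries $e^{X_i+\cdots+X_j}$ for $i\le j$ and $0$ otherwise. Then $Z_{m,n}=H(\bX_{m+1})\cdots H(\bX_n)$, where $\bX_k$ is the $k$th column of weights.

\begin{theorem}[{\cite[Theorem 1.1, Lemma 2.1, Propositions 2.7 and 4.1]{EKL}}]\label{thm:EKL}
The following hold.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item\label{it:braid} The maps that apply $\Pcal$ to the $k$th and $(k+1)$st terms of a sequence of columns are involutions, satisfy the braid relations, and commute when they are not adjacent. They therefore generate an action $\sigma\mapsto\Pcal_\sigma$ of the finite permutations.
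\item\label{it:H} If $(\mathbf T,\mathbf D)=\Pcal(\bX,\bX')$, then $\vs(\mathbf T)=\vs(\bX')$, $\vs(\mathbf D)=\vs(\bX)$, and $H(\bX)H(\bX')=H(\mathbf T)H(\mathbf D)$.
\item\label{it:burke} If all the $X_i\sim\LIG(\alpha)$ and $X_i'\sim\LIG(\alpha')$ are independent, then $(\mathbf D,\mathbf T)$ has the same law as $(\bX,\bX')$.
\end{enumerate}
\end{theorem}

The next statement combines the bound on the Cheeger constant of a log-concave law on $\R$ from \cite{Bob99} with the Poincar\'e-type inequalities of \cite{BH97}.

\begin{theorem}\label{thm:poincare}
For each $r\in[1,\infty)$ there is a constant $C_r$ such that, for every real random variable $S$ with a log-concave density and every smooth function $u$ with $u(S)\in L^r$,
\[
\|u(S)-\E u(S)\|_r\le C_r\operatorname{Var}(S)^{1/2}\,\|u'(S)\|_r .
\]
\end{theorem}

The last statement is used only for Theorem \ref{thm:construction}\ref{it:local} and Remark \ref{rem:cylinder}. It is \cite[Theorem 1.5 and Corollary 10.7]{DOV}, after a Brownian rescaling with $n=a^3$.

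\begin{theorem}\label{thm:DOV}
Replace $W^a$ in \eqref{eq:La} by independent two-sided Brownian motions with variance $2$ and drift $-2a$. As $a\to\infty$, the resulting function converges in distribution, uniformly on compact subsets of $\R^4_\uparrow$, to the full-space directed landscape $\Lcal^{\mathrm{full}}$. For every bounded set $B\subset\R^4_\uparrow$, there are $C,c>0$ such that, for all $u>0$,
\[
\Prob\Bigl(\sup_B\Bigl|\Lcal^{\mathrm{full}}(x,s;y,t)+\frac{(x-y)^2}{t-s}\Bigr|>u\Bigr)\le Ce^{-cu^{3/2}}.
\]
\end{theorem}

\end{document}
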